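\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\V}{\mathbb V}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\hPic}{\widehat{\mathrm{Pic}}}
\newcommand{\tPic}{\widetilde{\mathrm{Pic}}}

\title{A complex-analytic criterion for nef adelic line bundles,
and Beilinson--Bloch heights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which semipositive metrics on a line bundle over a smooth
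quasi-projective complex variety are adelic in the sense of Yuan--Zhang.
The criterion is a growth bound together with a weak modulus of continuity,
and it involves only complex points. It shows that Hain's biextension metric
is adelic for every family of homologically trivial cycles, which answers a
question of Y.~Song, and that relative K\"ahler--Einstein metrics of
canonically polarized families are adelic. We also prove a Torelli theorem:
the adelic height bundle of a normal function determines the variation of
Hodge structure that the normal function generates.
\end{abstract}

\tableofcontents

\section{Introduction}

The height pairing of Beilinson \cite{Be} and Bloch \cite{Bl} extends the
N\'eron--Tate pairing to homologically trivial cycles. For two families $Z,W$ of
such cycles over a smooth complex variety $S$, Hain \cite{Ha1} encoded the
archimedean heights of the fibers in a hermitian line bundle $\bar L_{Z,W}$.
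Brosnan and Pearlstein \cite{BP} computed the slopes of its metric along
holomorphic arcs. Song \cite{So} assembled these slopes into a geometric adelic
line bundle $\tilde L_{Z,W}$, and asked whether $\bar L_{Z,W}$ itself is adelic.

The difficulty is uniformity. Song's criterion for a metric to be adelic is
continuity on a hybrid Berkovich compactification, and estimates along single
arcs do not give this. We show that for semipositive metrics there is no need to
know the asymptotics at all. A crude bound on the oscillation of the metric
forces the non-archimedean limit to exist, to be continuous, and to be approached
uniformly.

\subsection{Semipositive adelic line bundles}

Let $X$ be a smooth projective complex variety of dimension $n$, let $D$ be a
simple normal crossing divisor, and put $U=X\setminus D$. Fix a K\"ahler form
$\omega_X$ with distance $d$, and a smooth metric on $\mathcal O(D)$ such that
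$g:=-\log\|1_D\|^2\geq1$. Put
\[
B_N(x)=\{y\in U: d(x,y)\leq e^{-Ng(x)}\}.
\]

\begin{definition}
A function $u:U\to\R$ is \emph{moderately continuous} if for every $\eps>0$
there is $N$ such that $|u(y)-u(x)|\leq\eps g(x)$ for all $x\in U$ and
$y\in B_N(x)$.
\end{definition}

We write metrics additively: $\|s\|^2=|s|^2e^{-\phi}$, with curvature
$dd^c\phi$. A metric is \emph{semipositive} if its local weights $\phi$ are
plurisubharmonic (psh).

\begin{theorem}[Theorem \ref{criterion}, Proposition \ref{chernweil}]\label{A}
Let $\phi$ be a continuous semipositive metric on an algebraic line bundle $L$
over $U$. Let $\phi_0$ be a smooth metric on some extension of $L$ to $X$. Then
$\bar L=(L,\phi)$ is adelic if and only if $\phi-\phi_0$ is moderately
continuous and bounded above by a multiple of $g$.

In that case $\bar L$ is nef, and its geometric part $\tilde L$ satisfies
$\tilde L^n=\int_U(dd^c\phi)^n$.
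\end{theorem}

In particular, a singular semipositive metric on $X$ is adelic as soon as it is
smooth on $U$ and its curvature grows at most polynomially along $D$ (Corollary
\ref{curvature}).

The proof uses Demailly's approximation by Bergman kernels \cite{De}. The idea
that a modulus of continuity reverses Demailly's inequality is due to Boucksom,
Favre and Jonsson \cite[\S5]{BFJ}, who used it for psh germs $\phi$ with
$e^\phi$ H\"older continuous. Chern--Weil theory for metrics assumed to be well
approximated by algebraic ones was developed in \cite{BBHJ}. For bundles already
known to be adelic, the integral formula is due to Guo \cite{Guo}. See also Dong
\cite{Do} on complex metrics and geometric nefness. What is new in Theorem
\ref{A} is the necessary and sufficient condition.

\subsection{Beilinson--Bloch height}

Let $S$ be a smooth quasi-projective complex variety of dimension $n$. Let
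$Y\to S$ be smooth and projective of relative dimension $k$, and let $p+q=k+1$.
As in \cite{So}, $CH^p_{\hom}(Y/S)$ is generated by the flat cycles with
homologically trivial fibers. An admissible normal function $\nu$ of a polarized
variation of weight $-1$ can be paired with itself. We write $\bar L_\nu$ for
the resulting hermitian line bundle and $\omega_\nu$ for its curvature.

\begin{theorem}[Theorem \ref{height}]\label{B}
Every $\bar L_{Z,W}$ is an integrable adelic line bundle. The resulting pairing
\[
CH^p_{\hom}(Y/S)\times CH^q_{\hom}(Y/S)\longrightarrow\hPic(S/\C)
\]
has Song's pairing as its geometric part. Every $\bar L_\nu$ is a nef adelic
line bundle, and $\tilde L_\nu^n=\int_S\omega_\nu^n$.
\end{theorem}

Adelic height bundles were constructed for sections of abelian schemes in
\cite{YZ}, for Gross--Schoen and Ceresa cycles in \cite{GZ1}, and for generalized
Ceresa cycles in \cite{Gu}. These constructions all rely on canonical metrics on
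abelian varieties or curves. The last formula extends the volume identity of
\cite{GZ1} to all normal functions. It gives a height inequality over complex
function fields (Corollary \ref{inequality}).

Over a curve, the degree of $\tilde L_\nu$ is only a number. The bundle
$\bar L_\nu$ remembers much more. Let $\V_\nu\subset\V_\Q$ be the smallest local
subsystem such that the class $[\nu]\in H^1(S,\V_\Q)$ comes from
$H^1(S,\V_\nu)$. It is a subvariation of Hodge structure.

\begin{theorem}[Corollary \ref{torelli}]\label{C}
Let $\nu_1,\nu_2$ be admissible normal functions of two polarized variations of
weight $-1$ on $S$. Then $\omega_{\nu_1}=\omega_{\nu_2}$ if and only if there is
an isomorphism $\V_{\nu_1}\cong\V_{\nu_2}$ of polarized rational variations
which sends $[\nu_1]$ to $[\nu_2]$.
\end{theorem}

For elliptic surfaces, such Betti forms were compared by DeMarco and Mavraki
\cite{DM}. Our proof lets monodromy act on the holomorphic variables alone, in
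the spirit of \cite{ACZ}.

Gao and Zhang \cite{GZ1,GZ2} conjecture that over a number field the whole
Beilinson--Bloch height is given by an adelic line bundle. We do not prove this
conjecture. Theorem \ref{B} establishes its archimedean part and the volume
identity, but says nothing about the finite places.

\subsection{K\"ahler--Einstein metrics}

The criterion also applies to metrics defined by a nonlinear equation.

\begin{theorem}[Theorem \ref{KE}]\label{D}
Let $Y\to S$ be smooth and projective with $K_{Y/S}$ relatively ample. With the
fiberwise K\"ahler--Einstein metric, $K_{Y/S}$ is a nef adelic line bundle on
$Y$.
\end{theorem}

The closest earlier results are those of Pille-Schneider \cite{PS} on hybrid
limits over a punctured disc, and of J.~Song, Sturm and Wang \cite{SSW} on stable
families. Our proof works over any base and does not use the minimal model
program.

\section{Adelic line bundles over complex varieties}

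We keep the notation $X,D,U,g$. Varieties are irreducible, and $C$ denotes a
positive constant which may change from line to line.

\subsection{Preliminaries on adelic line bundles}

We recall the definitions of \cite[\S\S2.5, 3.6]{YZ} in terms of metrics. A
\emph{model metric} on $L$ is the restriction of a continuous metric on a
$\Q$-line bundle $L'$ which extends $L$ to some projective model of $U$. The
pair $\bar L=(L,\phi)$ is \emph{adelic} if there are model metrics $\phi_i$ with
\[
|\phi-\phi_i|\leq\eps_i\,g,\qquad \eps_i\to0 .
\]
This is convergence in the \emph{boundary norm}. On a normal model, a divisor
with a non-negative Green function is effective. So the underlying bundles $L_i$
form a Cauchy sequence, and their limit is the \emph{geometric part}
$\tilde L\in\tPic(U/\C)$. The adelic line bundles form the group $\hPic(U/\C)$.

We call $\bar L$ \emph{strongly nef} if the $\phi_i$ can be chosen semipositive.
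It is \emph{nef} if there is a strongly nef $\bar A$ such that $a\bar L+\bar A$
is strongly nef for all integers $a\geq1$. It is \emph{integrable} if it is a
difference of two strongly nef bundles. The geometric parts of integrable
bundles have multilinear intersection numbers. For strongly nef bundles these
are the limits of the intersection numbers of the nef models
\cite[Proposition 4.1.1]{YZ}.

\subsection{Moderate continuity}

The function $\|1_D\|=e^{-g/2}$ is Lipschitz on $X$. Hence, for all $N$ beyond a
fixed constant and all $x\in U$, the ball of radius $e^{-Ng(x)}$ about $x$ does
not meet $D$, and
\begin{equation}\label{gslow}
|g(y)-g(x)|\leq1\qquad(y\in B_N(x)).
\end{equation}
We consider only such $N$.

\begin{lemma}\label{basic}
\begin{enumerate}
\item A smooth function on $U$ with $|du|\leq e^{Cg}$ is moderately continuous.
\item A limit in the boundary norm of moderately continuous functions is
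moderately continuous.
\item If $\phi$ is adelic, then $\phi-\phi_0$ is moderately continuous and
$O(g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By \eqref{gslow}, $|u(y)-u(x)|\leq e^{C+(C-N)g(x)}$ on $B_N(x)$. Since
$g\geq1$, this is uniformly small for large $N$.

(2) If $|u-u'|\leq\eps g$, then \eqref{gslow} gives
$|u(y)-u(x)|\leq|u'(y)-u'(x)|+3\eps g(x)$.

(3) By (2), resolution of singularities and uniform approximation, we may assume
that $\phi$ is a smooth metric on a smooth model $X'$, and that there is a
morphism $\rho:X'\to X$ which is the identity over $U$. Then $u=\phi-\phi_0$ is
a Green function of a $\Q$-divisor supported on $\rho^{-1}D$. So $|u|\leq Cg$,
and $|du|\leq e^{Cg}$ for a K\"ahler metric on $X'$. The Jacobian of $\rho$
vanishes only on $\rho^{-1}D$, so $|d\rho^{-1}|\leq e^{Cg}$. Now apply (1).
\end{proof}

\section{The criterion}

\subsection{Approximation by model metrics}

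We use the following standard consequence of the Ohsawa--Takegoshi extension
theorem and H\"ormander's estimates. It is the extension step in Demailly's
approximation of currents on projective manifolds \cite{De}.

\medskip\noindent
\textbf{(OT)} \emph{There are an ample line bundle $A$ on $X$, a smooth positive
metric $\psi$ on $A$, and a constant $C_0$ with the following property. Let $F$
be any line bundle on $X$ with a singular semipositive metric $\chi$, and let
$x$ be a point at which $\chi$ is finite. Then some $s\in H^0(X,F+A)$ satisfies
$\|s(x)\|_{\chi+\psi}=1$ and
$\int_X\|s\|^2_{\chi+\psi}\,\omega_X^n\leq C_0$.}

\begin{theorem}\label{criterion}
For a continuous semipositive metric $\phi$ on $L$, the following are
equivalent.
\begin{enumerate}
\item The metric $\phi$ is adelic.
\item The function $\phi-\phi_0$ is moderately continuous, and
$\phi-\phi_0\leq Cg$.
\item There are smooth semipositive model metrics $\phi_m$ on $L+\frac1mA$ such
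that $\phi_m-\frac1m\psi\to\phi$ in the boundary norm.
\end{enumerate}
If they hold, then $(L,\phi)$ is nef.
\end{theorem}

\begin{proof}
Lemma \ref{basic} gives (1)$\Rightarrow$(2), and (3)$\Rightarrow$(1) is clear.
Under (3), the model metrics $a\phi_m+(1-\frac am)\psi$ are semipositive for
$m\geq a$ and converge to $a\phi+\psi$. This proves nefness.

Assume (2), and let $L_X$ be the extension which carries $\phi_0$. For an
integer $l$, the metric $\phi_0+lg$ is smooth on $L_X+lD$. Also $g$ is
moderately continuous by Lemma \ref{basic}(1). So we may assume
$\phi\leq\phi_0$. The local weights of $\phi$ are then bounded above near $D$,
and they extend across $D$ as psh functions.

Let $s_1,\dots,s_r$ be an orthonormal basis of the space of sections of
$mL_X+A$ which are square integrable for $m\phi+\psi$. On $U$ put
\[
b_m=\sum_j\|s_j\|^2_{m\phi+\psi},\qquad
\phi_m=\frac1m\log\sum_j|s_j|^2=\phi+\frac1m\psi+\frac1m\log b_m .
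\]
The number $b_m(x)$ is the maximum of $\|s(x)\|^2$ over the sections of
$L^2$-norm one. By (OT),
\begin{equation}\label{lower}
\frac1m\log b_m\geq-\frac{\log C_0}{m}\qquad\text{on }U .
\end{equation}
In particular the $s_j$ have no common zero on $U$. Resolving their base ideal
gives a smooth model $X_m$ of $U$, and $m\phi_m$ is the pull-back of the
Fubini--Study metric by a morphism $X_m\to\mathbb P^{r-1}$. Thus $\phi_m$ is a
smooth semipositive model metric.

For the upper bound, fix $\eps>0$. Choose $N$ as in the definition of moderate
continuity, so large that $e^{-N}\leq\eps$. Work in a fixed finite atlas of $X$
which trivializes $L_X$ and $A$. On $B_N(x)$ the weight $m\phi+\psi$ exceeds its
value at $x$ by at most $Cm\eps g(x)+C$. The mean value inequality for $|s|^2$,
on a coordinate ball inside $B_N(x)$ of comparable radius, gives
\[
b_m(x)\leq Ce^{2nNg(x)}\,e^{Cm\eps g(x)} .
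\]
Therefore
\begin{equation}\label{upper}
\frac1m\log b_m\leq\Big(C\eps+\frac{2nN+C}{m}\Big)g ,
\end{equation}
where $C$ does not depend on $\eps$, $N$ or $m$. Let $m\to\infty$ and then
$\eps\to0$. The bounds \eqref{lower} and \eqref{upper} give (3).
\end{proof}

\begin{corollary}\label{curvature}
Let $\phi$ be a singular semipositive metric on a $\Q$-line bundle over $X$
which extends $L$. Suppose that $\phi$ is smooth on $U$ and that
$dd^c\phi\leq e^{Cg}\omega_X$ there. Then $(L,\phi)$ is a nef adelic line
bundle.
\end{corollary}

\begin{proof}
The function $u=\phi-\phi_0$ is bounded above and integrable on $X$. A smooth
function $v$ on a closed ball of radius $r$ about $0\in\R^{2n}$ satisfies
\[
|dv(0)|\leq C\big(r^{-2n-1}\|v\|_{L^1}+r\sup|\Delta v|\big),
\]
as one sees by writing $v$ as a harmonic function plus a Green potential. Apply
this to $u$ in a chart, with $r$ comparable to $e^{-Ng(x)}$ for one fixed $N$.
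We get $|du|\leq e^{Cg}$. Now use Lemma \ref{basic}(1), and apply Theorem
\ref{criterion} to a multiple of $L$.
\end{proof}

\begin{remark}
Moderate continuity cannot be omitted. On the trivial bundle over $\mathbb A^1$,
put $a_j=2^j$ and
\[
\phi(z)=\sum_{j\geq1}2^{-j}\log\big(|1-z/a_j|^2+a_j^{-2^{j+1}}\big).
\]
This function is smooth and subharmonic, and $\phi\leq2\log^+|z|+C$. We have
$\phi(a_j)=O(1)$ and $\phi(-a_j)=2\log a_j+O(1)$. So $\phi/\log|z|$ has no limit
at infinity, and $\phi$ is not adelic.
\end{remark}

\subsection{The Chern--Weil formula}

We include a proof of Guo's formula in the case we need. It completes the proof
of Theorem \ref{A}.

\begin{proposition}\label{chernweil}
If $\bar L_1,\dots,\bar L_n$ are adelic line bundles with semipositive metrics,
then
\[
\tilde L_1\cdots\tilde L_n=\int_Uc_1(\bar L_1)\wedge\dots\wedge c_1(\bar L_n).
\]
\end{proposition}

\begin{proof}
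By polarization it suffices to treat a single $\bar L=(L,\phi)$. Write
$M(\chi)=\int_U(dd^c\chi)^n$.

Let $\chi_1,\chi_2$ be continuous semipositive metrics on the same bundle over
$U$, with $\chi_2-\chi_1\geq cg$ for some $c>0$. We claim that
$M(\chi_1)\leq M(\chi_2)$. The metric $\max(\chi_1+t,\chi_2)$ equals $\chi_2$
outside a compact set, so its mass is $M(\chi_2)$ by Stokes' theorem. It equals
$\chi_1+t$ on open sets which exhaust $U$ as $t\to\infty$. This proves the
claim.

Choose an ample bundle $H$ on $X$ with a smooth positive metric $\beta$, such
that $\beta+g$ is a positive metric on $H+D$. Let $L'_m$ be the model which
carries $\phi'_m=\phi_m-\frac1m\psi$. Fix a rational $\delta>0$. For large $m$,
both $\phi_m'+\delta\beta$ and $\phi'_m+\delta(\beta+g)$ are semipositive, and
$|\phi'_m-\phi|\leq\delta g/2$. The claim gives
\[
M(\phi+\delta\beta)\leq(L'_m+\delta H+\delta D)^n,\qquad
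(L'_m+\delta H)^n\leq M(\phi+\delta(\beta+g)).
\]
The first inequality shows that all integrals
$\int_U(dd^c\phi)^j\wedge\omega_X^{n-j}$ are finite. So both masses are
polynomials in $\delta$. Let $m\to\infty$ and then $\delta\to0$.
\end{proof}

\section{Beilinson--Bloch height}

In this section $S=U=X\setminus D$.

\subsection{Preliminaries on normal functions}

Let $\V$ be a torsion-free polarizable integral variation of Hodge structure of
weight $-1$ on $S$. An admissible normal function $\nu$ is an extension
\[
0\to\V\to\E\to\Z\to0
\]
of admissible variations of mixed Hodge structure \cite{SZ,Ka}. A class in
$CH^p_{\hom}(Y/S)$ defines one, with $\V$ the variation $H^{2p-1}(Y_s,\Z(p))$
modulo torsion. The variation for the complementary codimension $q$ is
$\V^\vee(1)$.

On each fiber we have $V_\C=F^0V\oplus\overline{F^0V}$. So $1$ has a unique real
lift $e=e_\nu$ in $F^0E$. Griffiths transversality and reality give
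\[
\nabla e=\alpha+\bar\alpha,
\]
where $\alpha$ is a $(1,0)$-form with values in
$F^{-1}V\cap\overline{F^0V}=V^{-1,0}$.

Let $\mu$ be an admissible normal function of $\V^\vee(1)$. Hain \cite{Ha1}
attaches to the pair a hermitian line bundle $\bar L_{\nu,\mu}$, which is
bi-additive and compatible with pull-back. A polarization $Q:\V\to\V^\vee(1)$
gives $\bar L_\nu=\bar L_{\nu,Q\nu}$. We use two known facts.

\begin{itemize}
\item[(H)] Up to a universal non-zero factor, $c_1(\bar L_{\nu,\mu})$ equals
$\langle\nabla e_\nu\wedge\nabla e_\mu\rangle$. With the usual sign convention,
$\omega_\nu$ is semipositive: its value on a tangent vector $\xi$ is a fixed
positive multiple of the squared Hodge norm of $\alpha(\xi)$
\cite[\S\S7, 13]{Ha2}.
\item[(L)] The bundle $L_{\nu,\mu}$ is algebraic. It extends to a $\Q$-line
bundle on $X$, the Lear extension, whose metric is continuous outside the
singular locus $D^{\rm sing}$ of $D$ (\cite{Le}, \cite[\S6]{Ha2}, \cite{BP}).
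\end{itemize}

\subsection{The adelic height pairing}

\begin{lemma}\label{growth}
In the Hodge metric and the metric $\omega_X$, we have
$|\nabla e|\leq e^{Cg}$.
\end{lemma}

\begin{proof}
Work in a polydisc in which $D=\{t_1\cdots t_l=0\}$. A substitution
$t_j\mapsto t_j^a$ does not affect the assertion, so we may assume that the
local monodromies are unipotent, with logarithms $N_j$. Call a quantity
\emph{moderate} if it is $O(|t_1\cdots t_l|^{-C})$ on a smaller polydisc, with
$0\leq\arg t_j\leq2\pi$.

By admissibility, the Hodge filtrations extend to subbundles of the canonical
extensions of $\V$ and $\E$, and $F^0E$ still maps onto $\mathcal O$ \cite{Ka}.
Choose a local frame $f_1,\dots,f_r$ of the extended $F^0V$, and a section
$\sigma$ of the extended $F^0E$ which lifts $1$. In a flat basis each of them
is $\exp(\sum_jN_j\log t_j/2\pi i)$ times a holomorphic vector. So they and
their first derivatives are moderate. The inverse of the Euclidean norm of
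$f_1\wedge\dots\wedge f_r$ is moderate too.

The matrix of the Hodge metric in a flat basis is moderate, and so is its
inverse, by the norm estimates of \cite[\S5]{CKS}. The subspaces $F^0V$ and
$\overline{F^0V}$ are orthogonal for this metric. Hence
$\det(f_1,\dots,f_r,\bar f_1,\dots,\bar f_r)^{-1}$ is moderate.

Write $\sigma-\bar\sigma=w-\bar w$ with $w\in F^0V$, so that $e=\sigma-w$. By
Cramer's rule, $w$ and its first derivatives are moderate. Therefore $\nabla e$
is moderate.
\end{proof}

\begin{theorem}\label{height}
The bundle $\bar L_\nu$ is a nef adelic line bundle, and
$\tilde L_\nu^n=\int_S\omega_\nu^n$. The bundle $\bar L_{\nu,\mu}$ is an
integrable adelic line bundle, and its class in $\hPic(S/\C)$ is bi-additive.
For normal functions of cycles, its geometric part is the bundle of
\cite[Theorem 6.5]{So}.
\end{theorem}

\begin{proof}
Give $\V^\vee(1)$ an integral multiple of the dual polarization. By (H) and the
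Cauchy--Schwarz inequality,
\[
\bar M=\bar L_{\nu,\mu}+a\bar L_\nu+a\bar L_\mu
\]
is semipositive for a large integer $a$. Let $\bar L$ be one of $\bar L_\nu$,
$\bar L_\mu$, $\bar M$.

By (L), the weights of $\bar L$ in local frames of the Lear extension are
continuous on $X\setminus D^{\rm sing}$. They are psh on $S$, hence on
$X\setminus D^{\rm sing}$. Psh functions extend across analytic subsets of
codimension at least two, so they extend to $X$. By (H) and Lemma \ref{growth},
the curvature is at most $e^{Cg}\omega_X$. Corollary \ref{curvature} shows that
$\bar L$ is adelic and nef. So $\bar L_{\nu,\mu}$ is adelic and integrable. The
volume identity is Proposition \ref{chernweil}.

A holomorphic isometry between adelic line bundles has polynomial growth along
$D$, so it is algebraic. Thus bi-additivity holds in $\hPic(S/\C)$. Finally, the
geometric part commutes with pull-back, and over a curve it is the Lear
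extension. These two properties characterize Song's pairing.
\end{proof}

For a smooth curve $B$ with a morphism to $S$, put
$h_B(\nu)=\deg\tilde L_\nu|_B=\int_B\omega_\nu$. This is the geometric height of
$\nu$ over $\C(B)$; see \cite[\S6.3]{So} for its comparison with intersection
numbers of cycles. Let $\bar B$ be the smooth completion of $B$.

\begin{corollary}\label{inequality}
Suppose that $\omega_\nu^n$ is not identically zero. Let $H$ be an ample line
bundle on $X$ with a smooth positive curvature form $\omega_H$, and let
\[
0<c<\frac{\int_S\omega_\nu^n}{n\int_S\omega_\nu^{n-1}\wedge\omega_H}.
\]
Then there is a proper Zariski closed subset $T\subset S$ such that
$h_B(\nu)\geq c\deg H|_{\bar B}$ for every curve $B\to S$ whose image is not
contained in $T$.
\end{corollary}

\begin{proof}
We may assume that $c$ is rational. Let $L_m$ be the nef model which carries
$\phi_m$. There are rational numbers $\eps_m\to0$ such that
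$\tilde L_\nu-(L_m-\frac1mA-\eps_mD)$ is an effective boundary divisor. Choose
$l>0$ with $D+lH$ ample, and put $R_m=\frac1mA+\eps_m(D+lH)+cH$.

By Proposition \ref{chernweil}, $L_m^n>nL_m^{n-1}R_m$ for large $m$. By Siu's
inequality $L_m-R_m$ is big. So a multiple of $L_m-\frac1mA-\eps_mD-cH$ has a
non-zero section. Take $T$ to be its zero locus in $S$.
\end{proof}

The rank formula of \cite{GZ2} decides when the hypothesis on $\omega_\nu$
holds.

\subsection{A Torelli theorem}

We now use rational coefficients. Let $\mathbf H\subset V\rtimes GL(V)$ be the
Zariski closure of the monodromy group of $\E$, and let $W=\mathbf H\cap V$ be
its subgroup of translations. By Deligne's semisimplicity theorem, $\mathbf H/W$
is reductive, so the extension of local systems splits modulo $W$. If it splits
modulo a subsystem $W'$, then $\mathbf H$ fixes a lift of $1$ in $E/W'$, and so
$W\subset W'$. Thus $W$ is the fiber of $\V_\nu$.

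By Andr\'e's theorem \cite{An}, the identity component of $\mathbf H$ is normal
in the generic Mumford--Tate group of $\E$. Hence $\V_\nu$ is a subvariation. By
the theorem of the fixed part \cite{SZ,An}, the invariants of $\E/\V_\nu$ form a
constant subvariation. It maps onto $\Q$, so it contains the image of $e$ as a
flat section. Therefore $\nabla e$ takes values in $\V_\nu\otimes\R$.

\begin{theorem}\label{isotropic}
Let $P:\V\otimes\V\to\Q(1)$ be an alternating morphism of variations. Then
$P(\nabla e\wedge\nabla e)=0$ if and only if $\V_\nu$ is isotropic for $P$.
\end{theorem}

\begin{proof}
The condition is sufficient by the discussion above. For the converse, push out
$\E$ by the orthogonal projection onto $\V_\nu$. This does not change
$\nabla e$, so we may assume that $\mathbf H$ contains all translations. Write
$P(x,y)=Q(bx,y)$. Then $b$ is an endomorphism of the variation, and it is
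self-adjoint for $Q$ and for the Hodge metric. We must show that $b=0$. The
hypothesis says that $P(\alpha(\xi),\overline{\alpha(\eta)})=0$ for all tangent
vectors $\xi,\eta$ at the same point.

\emph{Step 1: separating the variables.} Trivialize $\E$ on the universal cover
$\tilde S$. For $\gamma\in\mathbf H(\C)$ and $s,t\in\tilde S$, let
$e_\gamma(s,t)$ be the lift of $1$ in $\gamma F_s^0E\cap\overline{F_t^0E}$. It
exists and is unique whenever $\gamma F^0_sV$ and $\overline{F_t^0V}$ are
complementary. Put
\[
\Lambda_\gamma(s,t)=P(\partial_se_\gamma,\bar\partial_te_\gamma).
\]
The tensor $\Lambda_1$ is meromorphic in $(s,\bar t)$ and vanishes on the
diagonal, so it vanishes identically. If $\gamma$ is a monodromy transformation,
then $\Lambda_\gamma$ is the pull-back of $\Lambda_1$ by a deck transformation
in $s$, so it vanishes too. For fixed $s$, the value $\Lambda_\gamma(s,s)$ is a
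regular function of $\gamma$ on a Zariski open subset of $\mathbf H$ which
contains the translations. By Zariski density it vanishes when $\gamma$ is the
translation by any $v\in V_\C$.

\emph{Step 2: translations.} For this $\gamma$ we have $e_\gamma=e_1+\Pi v$,
where $\Pi=\Pi(s,t)$ is the projection onto $\overline{F_t^0V}$ along $F_s^0V$.
Let $\theta:V^{0,-1}\to V^{-1,0}\otimes\Omega^1_S$ be the Kodaira--Spencer map.
On the diagonal, transversality gives
\[
(\partial_s\Pi)v=-\theta v^{0,-1},\qquad
(\bar\partial_t\Pi)v=\bar\theta v^{-1,0}.
\]
Thus $P(\alpha-\theta v^{0,-1},\bar\alpha+\bar\theta v^{-1,0})=0$. The two
components of $v$ are independent, so
\[
P(\theta_\xi x,\overline{\theta_\xi y})=0\qquad(x,y\in V^{0,-1}).
\]
Take $y=bx$. Since $b$ commutes with $\theta$, we get
$Q(\theta_\xi bx,\overline{\theta_\xi bx})=0$, and so $\theta bx=0$.

\emph{Step 3: the image of $b$.} We have an orthogonal decomposition
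$\V=\ker b\oplus\V'$ with $\V'=\operatorname{im}b$, and $P$ is non-degenerate on
$\V'$. By Step 2, the subbundles $F^0V'$ and $\overline{F^0V'}$ are flat. Let
$\alpha'$ be the $\V'$-component of $\alpha$. It is the
$\overline{F^0V'}$-component of the closed form $\nabla e$. So it is a closed
$(1,0)$-form, and hence a holomorphic vector-valued form on $\tilde S$.

The identity $P(\alpha'(s),\overline{\alpha'(t)})=0$ therefore extends from the
diagonal to all pairs $(s,t)$. Let $R\subset\overline{F^0V'}$ be the span of the
values of $\alpha'$. It is stable under monodromy, and $R\oplus\bar R$ is
isotropic for $P$. The section $e$ is flat modulo $\ker b+R+\bar R$, so its
image in the quotient is fixed by $\mathbf H$. As $\mathbf H$ contains all
translations, $R\oplus\bar R=V'_\C$. Thus $V'$ is both isotropic and
non-degenerate, and $V'=0$.
\end{proof}

\begin{corollary}\label{torelli}
Theorem \ref{C} holds.
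\end{corollary}

\begin{proof}
Apply Theorem \ref{isotropic} to $\nu=(\nu_1,\nu_2)$ and $P=Q_1\oplus(-Q_2)$ on
$\V_1\oplus\V_2$. By (H), $\omega_{\nu_1}=\omega_{\nu_2}$ if and only if
$\V_\nu$ is isotropic.

Suppose that it is. Each $\V_\nu\cap\V_i$ is then a subvariation which is
isotropic for a polarization, so it is zero. By minimality, $\V_\nu$ projects
onto $\V_{\nu_i}$. So $\V_\nu$ is the graph of an isometry
$\V_{\nu_1}\to\V_{\nu_2}$. This isometry sends $[\nu_1]$ to $[\nu_2]$, because
$[\nu]$ comes from $\V_\nu$. Conversely, the graph of such an isometry is
isotropic and contains $\V_\nu$.
\end{proof}

\section{K\"ahler--Einstein metrics}

\subsection{Preliminaries}

Let $\pi:Y\to S$ be smooth and projective of relative dimension $k$, with
$K=K_{Y/S}$ relatively ample. In this section $Y$ plays the role of $U$. By the
theorem of Aubin and Yau, $K$ has a unique metric $\phi$ which is positive on
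the fibers and satisfies
\begin{equation}\label{MA}
\det\big(\partial^2\phi/\partial z_a\partial\bar z_b\big)=e^\phi .
\end{equation}
Here $z_1,\dots,z_k$ are coordinates on a fiber, and the weight is taken in the
frame $dz_1\wedge\dots\wedge dz_k$. Schumacher \cite{Sc} proved that $\phi$ is
smooth and semipositive on the total space.

We choose $e^g$ to be semialgebraic, and replace $d$ by an equivalent
semialgebraic distance. We use the \L ojasiewicz inequality in the following
form \cite[\S2.6]{BCR}.

\medskip\noindent
\textbf{(\L)} \emph{Let $f$ and $P$ be continuous semialgebraic functions on a
semialgebraic set, with $P\geq2$ proper. Then $|f|\leq P^C$.}
\medskip

Applied to $Y\times_SY$, this shows that $g(y)\leq Cg(x)$ whenever
$\pi(x)=\pi(y)$.

Choose a very ample bundle $M$ on $S$ and $m\geq1$ such that $mK+\pi^*M$ is very
ample. The difference of the two Fubini--Study metrics gives a model metric
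$\phi_1$ on $K$ which is positive on the fibers. The ratio of the two sides of
\eqref{MA} for $\phi_1$ is a positive continuous semialgebraic function on $Y$.
Its logarithm is $O(g)$ by (\L). The maximum principle on each fiber gives
\begin{equation}\label{apriori}
|\phi-\phi_1|\leq Cg .
\end{equation}

\subsection{Proof of Theorem \ref{D}}

\begin{theorem}\label{KE}
The function $\phi-\phi_1$ is moderately continuous. Consequently $(K,\phi)$ is
a nef adelic line bundle on $Y$.
\end{theorem}

\begin{proof}
The second assertion follows from the first by \eqref{apriori}, Lemma
\ref{basic}(3) and Theorem \ref{criterion}. For the first, we identify two
nearby fibers away from a divisor, and compare the two solutions of \eqref{MA}.

\emph{Step 1: charts.} After increasing $m$, cover $Y$ by finitely many open
sets $Y_i=\{\sigma_i\neq0\}$, where $\sigma_i$ is a section of $mK$ over
$\pi^{-1}S_i$ and $S_i\subset S$ is affine. We can arrange that there are
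\'etale maps $t_i:S_i\to\mathbb A^{\dim S}$ and
$F_i=(t_i\circ\pi,z_i):Y_i\to\mathbb A^{\dim S+k}$. Let $d_i$ be the minimum of
$1/2$ and the distance to $X\setminus Y_i$.

Fix $x\in Y$, and put $s=\pi(x)$ and $G=g(x)$. By (\L), some $i$ satisfies
$d_i(x)\geq e^{-CG}$. We drop this index from $\sigma$, $F$ and $z$, and measure
$\sigma$ with $m\phi_1$. By (\L) on $Y_i\times_SY$ and on $Y_i\times_SY_i$,
\begin{equation}\label{loj}
\|\sigma(x)\|\geq e^{-CG},\qquad \|\sigma(y)\|\leq e^{CG},\qquad
d_i(y)\geq e^{-CG}\min(1,\|\sigma(y)\|)^C
\end{equation}
for all $y\in Y_s$. Here and below $C$ is independent of $x$ and of the
parameters $\eps,R,N$.

\emph{Step 2: translation.} Let $0<\eps<1/2$. We will choose $R$ large in terms
of $\eps$, and then $N$ large in terms of $R$ and $\eps$. The set
\[
T=\{y\in Y_s:\|\sigma(y)\|\geq e^{-RG}\}
\]
is compact and contains $x$. Regard $\phi$ and $\phi_1$ as functions on $Y_i$,
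using the frame $dz_1\wedge\dots\wedge dz_k$. By (\L), the norms of $dF$,
$(dF)^{-1}$ and $d\phi_1$ are at most $d_i^{-C}$. Applying (\L) to the
complement of the diagonal in the fiber product of $F$ with itself, we also see
that $F$ is injective on the ball of radius $d_i(y)^C$ about each $y\in Y_i$.

Let $x'\in B_N(x)$ and $v=F(x')-F(x)$, so that $|v|\leq e^{(C-N)G}$. Lift the
constant vector field $v$ through $F$. For large $N$, the bounds above and
\eqref{loj} show that its time-one flow $\Phi$ is defined near $T$, that
$\Phi(x)=x'$, and that on $T$
\[
|\phi_1\circ\Phi-\phi_1|\leq\eps,\qquad g\circ\Phi\leq g+1 .
\]
The map $\Phi$ sends fibers to fibers, and it is a translation in the
coordinates $z$. So $\phi'=\phi\circ\Phi$ solves \eqref{MA} on a neighborhood of
$T$ in $Y_s$. By \eqref{apriori}, $|\phi'-\phi|\leq CG$ on $T$.

\emph{Step 3: comparison.} On $T$ consider
\[
u=(1-\eps)\phi'+\frac\eps m\log|\sigma|^2-\phi
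 =(1-\eps)(\phi'-\phi)+\frac{2\eps}m\log\|\sigma\|+\eps(\phi_1-\phi).
\]
Where $\|\sigma\|=e^{-RG}$ we have $u\leq CG-2\eps RG/m$. We choose $R$ so that
this is negative. If $u$ attains its maximum at any other point of $T$, then
$(1-\eps)dd^c\phi'\leq dd^c\phi$ along the fiber at that point. Taking
determinants and using \eqref{MA}, we get
$\phi'-\phi\leq-k\log(1-\eps)\leq2k\eps$ there. In both cases
$\max_Tu\leq C\eps G$.

Evaluating at $x$ and using \eqref{apriori} and \eqref{loj}, we obtain
$\phi'(x)-\phi(x)\leq C\eps G$. The same argument applies with $\phi$ and
$\phi'$ exchanged. Hence
\[
|(\phi-\phi_1)(x')-(\phi-\phi_1)(x)|\leq C\eps\,g(x)\qquad(x'\in B_N(x)),
\]
where $N$ depends on $\eps$ but not on $x$.
\end{proof}

\begin{thebibliography}{BBHJ}
\bibitem[An]{An} Y.~Andr\'e, Mumford--Tate groups of mixed Hodge structures and
the theorem of the fixed part, Compositio Math. 82 (1992).
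\bibitem[ACZ]{ACZ} Y.~Andr\'e, P.~Corvaja, U.~Zannier, The Betti map associated
to a section of an abelian scheme, Invent. Math. 222 (2020).
\bibitem[Be]{Be} A.~Beilinson, Height pairing between algebraic cycles, Lecture
Notes in Math. 1289 (1987).
\bibitem[Bl]{Bl} S.~Bloch, Height pairings for algebraic cycles, J. Pure Appl.
Algebra 34 (1984).
\bibitem[BCR]{BCR} J.~Bochnak, M.~Coste, M.-F.~Roy, Real algebraic geometry,
Springer, 1998.
\bibitem[BBHJ]{BBHJ} A.~Botero, J.~I.~Burgos Gil, D.~Holmes, R.~de Jong,
Chern--Weil and Hilbert--Samuel formulae for singular Hermitian line bundles,
Doc. Math. 27 (2022).
\bibitem[BFJ]{BFJ} S.~Boucksom, C.~Favre, M.~Jonsson, Valuations and
plurisubharmonic singularities, Publ. RIMS 44 (2008).
\bibitem[BP]{BP} P.~Brosnan, G.~Pearlstein, Jumps in the Archimedean height,
Duke Math. J. 168 (2019).
\bibitem[CKS]{CKS} E.~Cattani, A.~Kaplan, W.~Schmid, Degeneration of Hodge
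structures, Ann. of Math. 123 (1986).
\bibitem[De]{De} J.-P.~Demailly, Analytic methods in algebraic geometry,
International Press, 2012.
\bibitem[DM]{DM} L.~DeMarco, N.~M.~Mavraki, Elliptic surfaces and intersections
of adelic $\R$-divisors, J. Eur. Math. Soc. 26 (2024).
\bibitem[Do]{Do} K.~Dong, One complex metric and geometric adelic nefness,
arXiv:2611.09319.
\bibitem[GZ1]{GZ1} Z.~Gao, S.-W.~Zhang, Heights of Ceresa and Gross--Schoen
cycles, arXiv:2407.01304.
\bibitem[GZ2]{GZ2} Z.~Gao, S.-W.~Zhang, Rank of normal functions and Betti
strata, arXiv:2601.11805.
\bibitem[Gu]{Gu} K.~Gu, The Beilinson--Bloch heights of generalized Ceresa
cycles, arXiv:2609.33223.
\bibitem[Guo]{Guo} R.~Guo, An integration formula of Chern forms on
quasi-projective varieties, arXiv preprint.
\bibitem[Ha1]{Ha1} R.~Hain, Biextensions and heights associated to curves of odd
genus, Duke Math. J. 61 (1990).
\bibitem[Ha2]{Ha2} R.~Hain, Normal functions and the geometry of moduli spaces
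of curves, in Handbook of Moduli I, International Press, 2013.
\bibitem[Ka]{Ka} M.~Kashiwara, A study of variation of mixed Hodge structure,
Publ. RIMS 22 (1986).
\bibitem[Le]{Le} D.~Lear, Extensions of normal functions and asymptotics of the
height pairing, thesis, University of Washington, 1990.
\bibitem[PS]{PS} L.~Pille-Schneider, Hybrid convergence of K\"ahler--Einstein
measures, Ann. Inst. Fourier 72 (2022).
\bibitem[Sc]{Sc} G.~Schumacher, Positivity of relative canonical bundles and
applications, Invent. Math. 190 (2012).
\bibitem[SSW]{SSW} J.~Song, J.~Sturm, X.~Wang, Continuity of the
Weil--Petersson potential, arXiv preprint, 2020.
\bibitem[So]{So} Y.~Song, Parametrization of geometric Beilinson--Bloch heights
via adelic line bundles, arXiv:2406.19912.
\bibitem[SZ]{SZ} J.~Steenbrink, S.~Zucker, Variation of mixed Hodge structure I,
Invent. Math. 80 (1985).
\bibitem[YZ]{YZ} X.~Yuan, S.-W.~Zhang, Adelic line bundles on quasi-projective
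varieties, Annals of Mathematics Studies, Princeton University Press, 2026.
\end{thebibliography}

\end{document}
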